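\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\tD}{\widetilde{\Delta}}
\newcommand{\oS}{\overline{S}}
\newcommand{\oW}{\overline{W}}
\newcommand{\oR}{\overline{R}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\udeg}{udeg}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}

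\begin{document}

\title{Degree of unirational parametrizations and specialization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The least degree of a unirational parametrization can increase by an arbitrary amount under specialization in a smooth family of complex projective threefolds. In the families constructed here, all fibers but one have a parametrization of degree two. The remaining fiber has no parametrization of degree below a prescribed bound, and no Galois parametrization of any degree. The method also excludes rational multisections of bounded degree for conic bundles over the plane with very general discriminant of large degree.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to decide whether a unirational parametrization of given degree survives when the coefficients of a variety are specialized. The ground field is $\CC$.

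For a fixed linear system the question was studied by Cid-Ruiz and Simis \cite{CS}. They compare the degree of a rational map $\PP^r_A\dashrightarrow\PP^s_A$ over a ring of coefficients $A$ with the degree of its specialization, provided both maps are generically finite. That proviso may fail merely because the parameters were badly chosen. It is therefore natural to fix the family of images, assume it smooth, and allow any parametrization. Write $\udeg(X)$ for the least degree of a dominant rational map $\PP^{\dim X}\dashrightarrow X$. The problem is then to bound $\udeg(X_0)$ in terms of $\udeg(X_t)$, where $X_t$ is a smooth projective family.

In degree one the answer is the theorem of Kontsevich and Tschinkel \cite{KT}, which builds on work of Nicaise and Shinder \cite{NS}: rationality specializes. This also disposes of curves and surfaces, for which unirational means rational. For maps in the opposite direction, $X\dashrightarrow\PP^{\dim X}$, the problem was raised in \cite{BDELU}, and there are positive results in \cite{CSt} and, for Galois maps of surfaces, in \cite{CE}. As remarked in \cite{CSt}, unirationality in families is less well understood than rationality.

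It will be shown that no bound exists, already in the first remaining case of degree two and dimension three. For every $N$ there is a smooth projective family of threefolds over a curve with
$$
\udeg(X_t)=2\quad\text{for all } t\neq0,\qquad\qquad \udeg(X_0)>N.
$$
Moreover, $X_0$ is not birational to the quotient of a rational variety by any finite group, although every other fiber is birational to such a quotient by an involution. Whether $X_0$ is unirational at all is not decided here.

The usual lower bound for $\udeg$ is the torsion order (see \cite{CL}). It cannot detect such a jump, since it does not increase under smooth specialization. The examples are conic bundles over $\PP^2$, and for these the closest earlier work is that of Diller, Ji and Riedl \cite{DJR}. As a step towards Iskovskikh's conjecture that some conic bundles are not unirational, they prove that a standard conic bundle with very general discriminant of degree at least $18$ has no rational multisection of degree two. They leave open whether it has a parametrization of degree two. The method below excludes both multisections and parametrizations of any given degree, once the discriminant is large enough.

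\smallskip

The paper is arranged as follows.

Section \ref{sec:notation} sets up the language and states the three theorems from the literature on which the proofs chiefly depend.

Section \ref{sec:covers} deals with rational surfaces covering the plane. Its main result says that a very general plane curve of degree $d$, together with an \'etale double cover of it, stays irreducible in every rational cover of degree at most $(d/200)^{1/7}$. Such covers form an unbounded family, and the difficulty lies with those whose branch curve has degree much larger than $d$.

Section \ref{sec:param} passes from surfaces to threefolds. A parametrization of a conic bundle fibers $\PP^3$ in curves, and a general line becomes a section of a fibered surface. The self-intersection of this section is estimated from both sides, independently of the genus of the fibers.

The specialization theorem is proved in Section \ref{sec:specialization}. The family is
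$$
X_t:\qquad u^2=(x_0^4+x_1^4+tx_2^4)\,v^2+2x_2^{d/2}\,vw+q(x_0,x_1,x_2)\,w^2,
$$
where $d$ is large and even and $q$ is a very general form of degree $d-4$. The bisection $w=0$ is a del Pezzo surface for $t\ne0$. At $t=0$ it becomes a cone over an elliptic curve, while the threefold remains smooth.

Section \ref{sec:applications} draws the consequences for very general conic bundles and for linear systems in the setting of \cite{CS}.

The principal statement is Theorem \ref{thm:main}. The other main results are Theorems \ref{thm:irreducible}, \ref{thm:degree} and \ref{thm:general}.

\section{Terminology and notation}\label{sec:notation}

\begin{definition}
A \emph{parametrization} of a variety $X$ of dimension $n$ is a dominant rational map $\varphi:\PP^n\dashrightarrow X$. It is \emph{Galois} if the extension $\CC(\PP^n)|\CC(X)$ is Galois. The least degree of a parametrization is denoted $\udeg(X)$, with $\udeg(X)=\infty$ if there is none.
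\end{definition}

Thus $X$ has a Galois parametrization exactly when it is birational to a quotient of a rational variety by a finite group.

\begin{notation}
Set $k=\CC(\PP^2)$. The letter $H$ stands for the class of a line and for any of its pullbacks. Throughout, $\Delta\subset\PP^2$ is a smooth curve of degree $d\geq5$ and $\tD\to\Delta$ is a connected \'etale double cover.

For a finite extension $L|k$, let $\pi:\oS\to\PP^2$ be the normalization of the plane in $L$. The \emph{branch curve} of $L$ is the reduced branch curve of $\pi$. The field $L$ is \emph{rational} if $\oS$ is a rational surface. By Castelnuovo's theorem, every subextension of a rational $L$ is rational.

On normal surfaces, Mumford's pullback and intersection product are used \cite{Mum61}. For effective divisors without common components, the product is a sum of nonnegative local terms at the common points.
\end{notation}

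\begin{definition}
Two conditions on $L$ will be considered.
\begin{enumerate}
\item[(N)] $\Delta$ is not in the branch curve, and $\Delta'\times_\Delta\tD$ is irreducible for each component $\Delta'$ of $\pi^{-1}(\Delta)$.
\item[(I)] $\Delta$ is not in the branch curve, and $\tD_L:=\pi^{-1}(\Delta)\times_\Delta\tD$ is irreducible.
\end{enumerate}
\end{definition}

Clearly (I) implies (N). A conic bundle is \emph{standard} if its base and total space are smooth and projective and its relative Picard number is one. Let $X\to\PP^2$ be a standard conic bundle with discriminant $\Delta$. Its singular fibers are pairs of distinct lines, and $\tD$ will always be the cover parametrizing these lines. It is the residue along $\Delta$ of the Brauer class of the generic fiber. Hence, under (N), the class of the conic $X_L$ is ramified along every component of $\pi^{-1}(\Delta)$, and in particular $X_L(L)=\emptyset$. See \cite{Pro} for these facts.

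\begin{theorem}[Sarkisov \cite{Sar80,Sar82}; see also \cite{Pro}]\label{thm:sarkisov}
Let $S$ be a projective surface. Every smooth conic over $\CC(S)$ is the generic fiber of a standard conic bundle $X_1\to S_1$, for some birational morphism $S_1\to S$. Its discriminant $\Delta_1$ is the ramification curve of the Brauer class on $S_1$. If $|4K_{S_1}+\Delta_1|\neq\emptyset$, then $X_1$ is not rational.
\end{theorem}

\begin{theorem}[Kodaira, Arakelov; see \cite{BHPV,Bea}]\label{thm:arakelov}
Let $Y\to T$ be a relatively minimal fibration of a smooth projective surface over a curve, with a section and with fibers of genus $g\geq1$. Then $K_{Y/T}$ is nef, and semiample over $T$. If $g=1$, its degree on a section is at least $1/12$ of the number of singular fibers.
\end{theorem}

\begin{theorem}[{Serre \cite[Theorem 5.3]{Ser}}]\label{thm:serre}
There is an integer $J$ such that every finite subgroup of $\mathrm{Bir}(\PP^2)$ has a normal abelian subgroup of rank at most $2$ and index at most $J$.
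\end{theorem}

Fix such a $J$ and set $d_0=200(4J)^7$. The following local computation is used several times.

\begin{lemma}\label{lem:local}
Let $f:Y\to\PP^2$ be a dominant morphism from a smooth variety, and let $Z$ be the divisor of zeros of $f^*\Omega^2_{\PP^2}\to\Omega_Y^2$. Call a prime divisor $G\subset Y$ \emph{simple} if it dominates $\Delta$ and has multiplicity one in $f^*\Delta$. Then every prime divisor contracted to a point occurs in $Z$, and $\ord_Gf^*\Delta\leq2\ord_GZ$ whenever $G$ is not simple.
\end{lemma}

\begin{proof}
Let $e=\ord_Gf^*\Delta$. Take local coordinates $(x,y)$ centered at a general point of $f(G)$, with $\Delta=\{x=0\}$ if $e>0$. If $G$ is contracted to a point, then
$$\ord_G(dx\wedge dy)\geq\ord_Gx+\ord_Gy-1\geq\ord_Gx\geq\max\{1,e\}.$$
If $e\geq2$, then $\ord_G(dx\wedge dy)\geq e-1\geq e/2$.
\end{proof}

\section{Rational covers of the plane}\label{sec:covers}

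\subsection{Tangencies with a very general curve}

For the complete linear system, inequalities of the next type are due to Chen \cite{Chen} and to Pacienza and Rousseau \cite{PR}. A version with base points is needed here. The proof follows the variational method of Clemens, Ein and Voisin.

\begin{proposition}\label{prop:tangency}
Let $F_0$ and $h\neq0$ be ternary forms of degrees $d$ and $a\leq4$. Set $\Lambda=\{h=0\}$ and $V=H^0(\PP^2,\OO(d-a))$. Assume that $\Delta=\{F_0+hq=0\}$ is smooth for general $q\in V$. If $q$ is very general, then
\begin{equation}\label{eq:tangency}
\sum_{y\in\nu^{-1}(\Delta)}(\ord_y\nu^*\Delta-1)\;\leq\;2g(C)-2+7\deg\nu^*H
\end{equation}
for every nonconstant morphism $\nu:C\to\PP^2$ from a smooth connected projective curve whose image is not contained in $\Delta\cup\Lambda$.
\end{proposition}

\begin{proof}
With $g=g(C)$, $e=\deg\nu^*H$ and $i=\#\nu^{-1}(\Delta)$, the inequality reads $2g-2+i\geq(d-7)e$. By the Riemann--Hurwitz formula one may assume that $\nu$ is birational onto its image. The pairs $(q,\nu)$ fall into countably many algebraic families, so it suffices to treat a general member of a family dominating $V$. After slicing the base and passing to a cover, this is a smooth family of curves $\mathcal C\to Q$ with $Q$ \'etale over $V$, together with a morphism $\nu:\mathcal C\to\PP^2$. One may also assume that the divisor of $F\circ\nu$, where $F=F_0+hq$, is supported on disjoint sections $s_1,\dots,s_i$.

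On a general fiber $C$, let $\mathcal N$ and $\mathcal N'$ be the quotients, modulo torsion, of $\nu^*T_{\PP^2}$ by $T_C$ and of $\nu^*T_{\PP^2}(-\log\Delta)$ by $T_C(-\sum s_j)$. These line bundles agree generically, and
$$\deg\mathcal N\leq3e+2g-2,\qquad\deg\mathcal N'\leq(3-d)e+2g-2+i.$$
An element $v\in V$ is a vector field on $Q$. Lift it locally to vector fields $\tilde v$ on $\mathcal C$ tangent to the sections. The vectors $d\nu(\tilde v)$ glue to a section $\sigma(v)\in H^0(C,\mathcal N)$, linear in $v$. In an affine chart of the plane, differentiating $F\circ\nu$ along $\tilde v$ gives, on $C$,
$$dF(d\nu(\tilde v))+(hv)\circ\nu\equiv0\pmod{F\circ\nu}.$$
Let $w$ be a form of degree $d-a-1$ and let $x_\alpha,x_\beta$ be coordinates. The terms $hv$ cancel in the combination $x_\alpha\sigma(x_\beta w)-x_\beta\sigma(x_\alpha w)$, which is therefore a regular section of $\mathcal N'\otimes\nu^*\OO(1)$. If one of these sections is nonzero, then $2g-2+i\geq(d-4)e$.

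If they all vanish, then $\sigma(v)=v\cdot\sigma_0$ for a rational section $\sigma_0$ of $\mathcal N\otimes\nu^*\OO(a-d)$ independent of $v$. It is regular because $V$ has no base points. If $\sigma_0\neq0$, then $2g-2\geq(d-a-3)e\geq(d-7)e$.

Finally, if $\sigma=0$ on the general fiber, then $\nu(\mathcal C)$ is a single curve, independent of $q$. Bertini's theorem on its normalization bounds the left side of \eqref{eq:tangency} by the degree of the divisor of $h\circ\nu$. This is at most $4e\leq2g-2+7e$.
\end{proof}

\begin{definition}\label{def:admissible}
The pair $(\Delta,\tD)$ is \emph{admissible} if there is a plane curve $\Lambda$ of degree at most $4$, possibly empty, such that:
\begin{enumerate}
\item[(A1)] inequality \eqref{eq:tangency} holds for every nonconstant $\nu$ with image not contained in $\Delta\cup\Lambda$;
\item[(A2)] every rational quadratic extension of $k$ with branch curve in $\Lambda$ satisfies (I).
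\end{enumerate}
\end{definition}

\subsection{Components of a preimage}

\begin{lemma}\label{lem:components}
Let $L|k$ be any finite extension, and let $\beta$ be the degree of its branch curve with $\Delta$ omitted.
\begin{enumerate}
\item[\rm(i)] Write $\pi^*\Delta=M+M'$, with $M,M'$ effective and without common components. If $M'$ is reduced, then $M\cdot M'\leq\beta\,H\cdot M$.
\item[\rm(ii)] If the branch curve has degree less than $d/2$, then $\pi^{-1}(\Delta)$ is irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Delta_1=(\pi^*\Delta)_{\rm red}$ and let $D$ be a component of it. One has $K_{\oS}+\Delta_1=\pi^*(K_{\PP^2}+\Delta)+R'$, where $R'$ is bounded by the pullback of the branch curve with $\Delta$ omitted. Hence $(K_{\oS}+\Delta_1)\cdot D\leq(d-3+\beta)H\cdot D$.

On the minimal resolution $S$, the pullback of $K_{\oS}+D$ is the sum of $K_S$, the strict transform of $D$, and an effective exceptional divisor. So $(K_{\oS}+D)\cdot D\geq2g(D)-2$, where $g(D)$ is the geometric genus. By Riemann--Hurwitz for $D\to\Delta$, this is at least $(d-3)H\cdot D$. Thus $D\cdot(\Delta_1-D)\leq\beta H\cdot D$. Now sum over the components $D$ of $M$, with their multiplicities, noting that $M'\leq\Delta_1-D$.

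(ii) Here $\pi^*\Delta$ is reduced. If it is reducible, choose $M\neq0$ with $H\cdot M\leq dH^2/2$. The Hodge index theorem gives $M^2\leq(H\cdot M)^2/H^2\leq\frac d2H\cdot M$. Hence $M\cdot M'=dH\cdot M-M^2\geq\frac d2H\cdot M$, contradicting (i).
\end{proof}

\subsection{The ramification of a rational cover}

\begin{setup}\label{setup:cover}
Let $L|k$ be rational of degree $m\geq2$, and let $S\to\oS$ be the minimal resolution. Let $R\sim K_S+3H$ be the Jacobian divisor of $S\to\PP^2$ and set $b=R\cdot H$. Write
$$R=\sum_\alpha r_\alpha G_\alpha+(\text{exceptional part}),\qquad 1\leq r_\alpha<m,$$
and let $\oR$ and $\overline G_\alpha$ denote the images on $\oS$. The branch curve has degree at most $b$.
\end{setup}

Rationality enters through the following bounds, which are linear in $b$.

\begin{lemma}\label{lem:nef}
The divisor $R$ is nef, $R^2\leq6b$, and the Picard number $\rho$ of $S$ satisfies $\rho+2\leq6b-R^2$.
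\end{lemma}

\begin{proof}
By the cone theorem, each $K_S$-negative extremal ray is spanned by a curve $C$ with $-K_S\cdot C\leq3$. It is not exceptional, since the resolution is minimal. So $H\cdot C\geq1$, and $R$ is nef. The inequalities follow from $R^2=K_S^2+6b-9m$ and $K_S^2=10-\rho\leq9$.
\end{proof}

\begin{lemma}\label{lem:bad}
Assume {\rm(A1)} and that $\Delta$ is not in the branch curve. Call a point of $\oS$ \emph{bad} if it is a singular point of $\pi^{-1}(\Delta)$, and set
$$w_\alpha=\sum_{x\ \mathrm{bad}}(\overline G_\alpha\cdot\pi^*\Delta)_x.$$
Then the sum of the $r_\alpha w_\alpha$ over the $G_\alpha$ not lying over $\Lambda$ is at most $31mb$. The sum over the remaining $G_\alpha$ is at most $4md$.
\end{lemma}

\begin{proof}
The last assertion follows from $w_\alpha\leq dH\cdot G_\alpha$ and $H\cdot\pi^*\Lambda\leq4m$.

Let $G=G_\alpha$ not lie over $\Lambda$, and put $r=r_\alpha$. Let $g$ be the genus of its normalization, and let $s$ be the number of points of the normalization that map to exceptional curves of $S$. Suppose that $y$ is not one of these points and that $\Delta$ has order one at $y$. Then $\oS$ is smooth at the image of $y$, and the equation of $\Delta$ has nonzero differential there. So this image is not bad. Since $n\leq2(n-1)$ for $n\geq2$, condition (A1) gives
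$$w_\alpha\leq s+2(2g-2+7H\cdot G)\leq2(2g-2+s)+14H\cdot G.$$
Every exceptional curve occurs in $R$ by Lemma \ref{lem:local}, so $s\leq G\cdot(R-rG)$. By adjunction, $2g-2\leq K_S\cdot G+G^2$. As $K_S\cdot G\leq R\cdot G-3$, this also gives $-G^2\leq R\cdot G$. Therefore
$$2g-2+s\leq2R\cdot G-(r-1)G^2\leq(r+1)R\cdot G\leq 2m\,R\cdot G.$$
Since $R$ is nef, the sum in question is at most $4mR^2+14b\leq31mb$.
\end{proof}

The next step compares the sheets of the cover with one another. The Hodge index theorem on fiber products of covers of the plane was used, for another purpose, by Kulikov \cite{Kul}.

\begin{notation}\label{not:galois}
Let $\Gamma$ be the group of the Galois closure of $L|k$, and let $\varpi:\oW\to\PP^2$ be the normalization in that closure. There are $m$ morphisms $\overline p_1,\dots,\overline p_m:\oW\to\oS$ over $\PP^2$. They have degree $n=|\Gamma|/m$ and are permuted transitively by $\Gamma$.

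Choose an equivariant projective resolution $W\to\oW$ on which they lift to morphisms $p_i:W\to S$, and on which, for $i\neq j$, the scheme-theoretic preimage $E_{ij}$ of the diagonal under $(p_i,p_j)$ is a Cartier divisor. Set $R_i=p_i^*R$.

For real divisor classes on $W$ put $\pair AB=(A\cdot B)/n$. Then each $p_i^*$ is an isometry, $\pair HH=m$ and $\pair{R_i}H=b$. By the Hodge index theorem, $\|A\|=\sqrt{-\pair AA}$ is a Euclidean norm on $H^\perp$. Divisors on $\oW$ are identified with their pullbacks to $W$.
\end{notation}

\begin{lemma}\label{lem:coincidence}
For $i\neq j$ put $\theta_{ij}=\pair{E_{ij}}H/b$. Then:
\begin{enumerate}
\item[\rm(i)] $E_{ij}\leq R_i$;
\item[\rm(ii)] $\sum_{j\neq i}\theta_{ij}\geq1$ for each $i$;
\item[\rm(iii)] $\|E_{ij}-\theta_{ij}R_i\|^2\leq12b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E=E_{ij}$ and $\theta=\theta_{ij}$.

(i) Let $z$ be a local equation of $E$. In local analytic coordinates on $S$ one has $p_j=p_i+z\xi$, where the vector $\xi$ vanishes nowhere. Both maps have the same composite with $S\to\PP^2$. Hence the Jacobian matrix of $S\to\PP^2$, evaluated at $p_i$, annihilates $\xi$ modulo $z$. Its determinant is then divisible by $z$.

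(ii) At a general point of $G_\alpha$ the cover has the form $(x,y)\mapsto(x^{r_\alpha+1},y)$. Composing $p_i$ with the $r_\alpha$ nontrivial local deck transformations $(x,y)\mapsto(\zeta x,y)$ gives $r_\alpha$ of the maps $p_j$. For each of them $E_{ij}$ is locally $p_i^*G_\alpha$. So $\sum_jE_{ij}\geq R_i$ along every curve not contracted by $W\to\PP^2$. Now intersect with $H$.

(iii) Compute in two ways the degree $\lambda$ of the pullback of the diagonal class of $S\times S$ under $(p_i,p_j)$. The normal bundle of the diagonal is $T_S$, so \cite[Proposition 6.1(a)]{Ful} gives $\lambda=-p_i^*K_S\cdot E-E^2$. On the other hand, let $e_1=H,e_2,\dots,e_\rho$ be an orthogonal basis of $H^2(S,\mathbb R)$. Since $S$ is rational, these are divisor classes, and the K\"unneth decomposition of the diagonal gives
$$\frac\lambda n=2+\sum_{l=1}^\rho\frac{\pair{p_i^*e_l}{p_j^*e_l}}{e_l^2}\leq2+\rho.$$
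Indeed, the term $l=1$ equals $1$, and the others are at most $1$ by the Cauchy--Schwarz inequality in $H^\perp$.

By (i) and Lemma \ref{lem:nef}, $\pair{p_i^*K_S}E\leq\pair{R_i}E\leq R^2$. Hence $-\pair EE\leq R^2+\rho+2\leq6b$, and
$$\|E-\theta R_i\|^2\leq6b+(2\theta-\theta^2)R^2\leq12b.\qedhere$$
\end{proof}

\subsection{The irreducibility theorem}

\begin{theorem}\label{thm:irreducible}
Let $(\Delta,\tD)$ be admissible. Then every rational extension $L|k$ of degree $m$ with $200m^7\leq d$ satisfies {\rm(I)}.
\end{theorem}

\begin{proof}
The proof is by induction on $m$, the case $m=1$ being trivial. Let $m\geq2$, and use Setup \ref{setup:cover} and Notation \ref{not:galois}.

\smallskip
\emph{Step 1: the case $b\leq16m^4$.} Here $b<d/2$, so $\Delta$ is not in the branch curve. The Galois closure has the same branch curve as $L$, so $\varpi^{-1}(\Delta)$ is irreducible by Lemma \ref{lem:components}(ii). Its function field is then Galois over $\CC(\Delta)$ with group $\Gamma$.

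Suppose that (I) fails. Then $\CC(\tD)$ embeds over $\CC(\Delta)$ in the function field of $\pi^{-1}(\Delta)$. By Galois theory, it is the function field of the preimage of $\Delta$ in a quadratic subextension of $L$. That subextension is rational and fails (I), so by induction it equals $L$.

Thus $m=2$, and the normalization of $\pi^{-1}(\Delta)$ is \'etale over $\Delta$. It follows that $\pi^{-1}(\Delta)$ has two branches at each of its points on $\oR$, so all these points are bad. Let $b'$ be the degree of the part of the branch curve outside $\Lambda$. Lemma \ref{lem:bad} gives $db'\leq62b\leq62(b'+4)$. This forces $b'=0$, contradicting (A2).

\smallskip
From now on assume that $b>16m^4$.

\smallskip
\emph{Step 2: blocks of sheets.} Call $\{i,j\}$ an \emph{edge} if $\theta_{ij}\geq1/m$. This defines a $\Gamma$-invariant graph on $\{1,\dots,m\}$, which has no isolated vertex by Lemma \ref{lem:coincidence}(ii). Call its connected components \emph{blocks}. They determine a proper subextension $L_1\subset L$, such that $i$ and $j$ lie in the same block exactly when $p_i^*$ and $p_j^*$ agree on $L_1$. By induction, $L_1$ satisfies (I).

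For a block $\mathfrak b$, let $R_{\mathfrak b}$ be the average of the $R_i$ with $i\in\mathfrak b$. If $\{i,j\}$ is an edge, Lemma \ref{lem:coincidence}(iii) shows that $E_{ij}/\theta_{ij}$ is at distance at most $m\sqrt{12b}$ from both $R_i$ and $R_j$. Two vertices of a block are joined by a path of at most $m-1$ edges. Consequently
\begin{equation}\label{eq:close}
\|A-R_{\mathfrak b}\|\leq2m^2\sqrt{12b}\leq7m^2\sqrt b
\end{equation}
whenever $A=R_i$ with $i\in\mathfrak b$, or $A=E_{ij}/\theta_{ij}$ with $\{i,j\}$ an edge of $\mathfrak b$.

Since $\Delta$ has irreducible preimage for $L_1$, the stabilizer of a component $D$ of $\varpi^{-1}(\Delta)$ acts transitively on the blocks. So $\pair{R_{\mathfrak b}}D$ is independent of $\mathfrak b$. As $\Gamma$ is transitive on the components, it is independent of $D$ as well.

\smallskip
\emph{Step 3: an estimate.} Write $\varpi^*\Delta=M+M'$, with $M,M'$ effective and without common components, and define $\mu$ by $\pair MH=\mu dm$. Suppose that
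\begin{equation}\label{eq:test}
\mu\geq m^{-2}\qquad\text{and}\qquad\pair M{M'}\leq b\pair MH.
\end{equation}
The claim is that, for every $i$ and every edge $\{i,j\}$,
\begin{equation}\label{eq:equidistribution}
\pair{R_i}M\geq\frac{db}{2m^2},\qquad\qquad\pair{E_{ij}}M\geq\frac{db}{2m^3}.
\end{equation}
The class $M-\mu dH$ lies in $H^\perp$, and
$$\|M-\mu dH\|^2=\pair M{M'}-\mu(1-\mu)d^2m\leq b\mu dm.$$
The last paragraph of Step 2 gives $\pair{R_{\mathfrak b}}M=\mu db$. For $A$ as in \eqref{eq:close}, the Cauchy--Schwarz inequality yields
$$\pair AM\geq\mu db-7m^2b\sqrt{\mu dm}\geq\tfrac12\mu db,$$
because $\mu d\geq196m^5$. This proves \eqref{eq:equidistribution}.

\smallskip
\emph{Step 4: $\Delta$ is not in the branch curve.} Otherwise, let $M_1\neq0$ be the part of $\pi^*\Delta$ formed by its multiple components, and put $M=\overline p_1^*M_1$. Then \eqref{eq:test} holds, since $H\cdot M_1\geq d$ and Lemma \ref{lem:components}(i) applies on $\oS$. The pullback of $M_1$ to $S$ is bounded by that of $\Delta$ and has no simple component. By Lemma \ref{lem:local} it is at most $2R$. Hence $\pair{R_1}M\leq2R^2\leq12b$, contradicting \eqref{eq:equidistribution}.

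\smallskip
\emph{Step 5: $\tD_L$ is irreducible.} Let $D$ be a component of $\varpi^{-1}(\Delta)$ and let $\widetilde D$ be a component of $D\times_\Delta\tD$. Each $\overline p_i$ induces a map $\tilde p_i:\widetilde D\to\tD_L$ onto a component. Say that $D$ \emph{separates} $\{i,j\}$ if $\tilde p_i(\widetilde D)\neq\tilde p_j(\widetilde D)$. This does not depend on the choice of $\widetilde D$.

If $D$ separates no edge, then $\tilde p_i(\widetilde D)$ depends only on the block of $i$. So a general fiber of $\tD_L\to\tD_{L_1}$ lies in a single component of $\tD_L$. Every component dominates the irreducible curve $\tD_{L_1}$, hence $\tD_L$ is irreducible, as required.

It remains to exclude that some edge $\{i,j\}$ is separated. Let $M$ be the sum of all components separating it. It is invariant under the stabilizer of $i$ and $j$, whose index in $\Gamma$ is at most $m^2$. So $\mu\geq m^{-2}$. By Step 4 the divisor $\varpi^*\Delta$ is reduced, and Lemma \ref{lem:components}(i) on $\oW$ completes the verification of \eqref{eq:test}.

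Let $\overline E$ be the pushforward of $E_{ij}$ to $\oW$, and let $z\in\overline E\cap D$ with $D\subset M$. Then $\overline p_i(z)=\overline p_j(z)$. So, for a point $\tilde z\in\widetilde D$ over $z$, the point $\tilde p_i(\tilde z)=\tilde p_j(\tilde z)$ lies on two components of $\tD_L$. As $\tD_L$ is \'etale over $\pi^{-1}(\Delta)$, the point $\overline p_i(z)$ is bad. Now $\overline E\leq\overline p_i^*\oR$ and $M\leq\overline p_i^*\pi^*\Delta$. The local projection formula and Lemma \ref{lem:bad} give
$$\frac{db}{2m^3}\leq\pair{E_{ij}}M\leq\sum_{x\ \mathrm{bad}}(\oR\cdot\pi^*\Delta)_x\leq31mb+4md.$$
But $31mb<db/(4m^3)$ because $d>124m^4$, and $4md<db/(4m^3)$ because $b>16m^4$. This is a contradiction.
\end{proof}

For Galois extensions no bound on the degree is necessary.

\begin{corollary}\label{cor:galois}
If $(\Delta,\tD)$ is admissible and $d\geq d_0$, then every rational Galois extension $L|k$ satisfies {\rm(N)}.
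\end{corollary}

\begin{proof}
If $\Delta$ were in the branch curve, no component of its pullback to $S$ would be simple. By Lemma \ref{lem:local}, that pullback would be at most $2R$. Then $|2K_S|=|2R-6H|$ would be nonempty, which is impossible on a rational surface.

Let $\Gamma=\Gal(L|k)$, let $A\subset\Gamma$ be given by Theorem \ref{thm:serre}, and let $A^2$ be its subgroup of squares. Then $A^2$ is normal in $\Gamma$ of index at most $4J$. So its fixed field $L_1$ satisfies (I), by Theorem \ref{thm:irreducible}.

Let $D$ be a component of $\pi^{-1}(\Delta)$, with stabilizer $\Gamma_D=\Gal(\CC(D)|\CC(\Delta))$. By (I), $\Gamma_D$ surjects onto $\Gamma/A^2$. Hence $A_D=\Gamma_D\cap A$ surjects onto $A/A^2$ and so has odd index in $A$. It follows that $\Gamma_D\cap A^2=A_D^2$, and every quadratic character of $\Gamma_D$ is trivial on this subgroup. Thus, if $\CC(\tD)$ were contained in $\CC(D)$, it would already lie in the function field of the preimage of $\Delta$ for $L_1$. This contradicts (I).
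\end{proof}

\section{Parametrizations of a conic bundle}\label{sec:param}

\begin{setup}\label{setup:param}
Let $X\to\PP^2$ be a standard conic bundle with discriminant $\Delta$, and let $\varphi:\PP^3\dashrightarrow X$ be a parametrization. The composite $f:\PP^3\dashrightarrow\PP^2$ is given by coprime forms of some degree $\delta$.

Let $L$ be the algebraic closure of $k$ in $\CC(\PP^3)$, which is rational by Castelnuovo's theorem. Let $C$ be the smooth projective curve over $L$ with function field $\CC(\PP^3)$, and let $g$ be its genus. Then $\varphi$ induces a morphism $C\to X_L$ of some degree $c$, and $\deg\varphi=c\,[L:k]$. If $\varphi$ is Galois, so are $L|k$ and $C\to X_L$.

Through Proposition \ref{prop:bound}, \emph{assume that $L$ satisfies} (N).
\end{setup}

\subsection{Fibers of genus zero}

\begin{lemma}\label{lem:genuszero}
If $g=0$, then $d<12$.
\end{lemma}

\begin{proof}
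The Brauer class of $X_L$ is nonzero and is split by the function field of the conic $C$. By Witt's theorem it equals the class of $C$. Apply Theorem \ref{thm:sarkisov} to $C$ and $\oS$. The resulting threefold $X_1$ is rational, and by (N) its discriminant $\Delta_1$ contains every curve of $S_1$ dominating $\Delta$. Let $Z\sim K_{S_1}+3H$ be the Jacobian divisor of $S_1\to\PP^2$. By Lemma \ref{lem:local}, $4Z+\Delta_1$ is at least the pullback of $\Delta$. So $|4K_{S_1}+\Delta_1|$ would be nonempty if $d\geq12$.
\end{proof}

\subsection{Restriction to a general line}

In this subsection $g\geq1$. Apply Lemma \ref{lem:local} to $f$ on its domain, whose complement has codimension at least two. Let $Z\subset\PP^3$ be the divisor defined there, and let $\sigma$ be the total degree of the simple divisors. Then
\begin{equation}\label{eq:sigma}
d\delta\leq\sigma+2\deg Z.
\end{equation}

Spread out the minimal regular models of $C$ over the local rings of the components of $\pi^{-1}(\Delta)$. This gives a smooth open set $U\subset\oS$ meeting each component, and a smooth threefold $\YY$, flat and projective over $U$, with generic fiber $C$ and with $K_\YY$ nef on the fibers. Choose a smooth projective model $P$ of $\CC(\PP^3)$ with morphisms to $\PP^3$, to $X$, to $\oS$ and, over $U$, to $\YY$. If $\varphi$ is Galois, choose it so that $G_0=\Gal(C/X_L)$ acts regularly.

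Shrink $U$, still meeting each component, so that:
\begin{itemize}
\item $P$ is flat over $U$, and $P\to\YY$ is an isomorphism over $U\setminus\pi^{-1}(\Delta)$;
\item at every point of $P$ or $\YY$ above $U\cap\pi^{-1}(\Delta)$, the image of the differential of the map to $U$ contains the tangent line of $\pi^{-1}(\Delta)$.
\end{itemize}
The second property follows from generic smoothness, applied to a stratification of the preimage of $\pi^{-1}(\Delta)$.

Let $T\subset\PP^3$ be a general line. It misses any prescribed subset of codimension two. In particular $P\to\PP^3$ is an isomorphism near $T$, so $T$ maps to $\oS$. Let $Y\to T$ be the relatively minimal model of the generic fiber of $P\times_{\oS}T\to T$.

The line meets the simple divisors in $\sigma$ points, to be called \emph{simple points}. At such a point $a$, the curve $T$ crosses $\pi^{-1}(\Delta)$ transversally inside $U$. Hence, over a neighborhood of $a$, the surfaces $P\times_{\oS}T$, $\YY\times_UT$ and $X\times_{\PP^2}T$ are smooth, and the second one coincides with $Y$. Define a birational morphism $Y'\to Y$ by replacing $Y$ with $P\times_{\oS}T$ near each simple point, making no change elsewhere.

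The inclusion $T\subset P$ gives a section $s$ of $Y'\to T$. Let $K$ be the pullback of $K_{Y/T}$ to $Y'$. By Theorem \ref{thm:arakelov} and adjunction,
\begin{equation}\label{eq:height}
K^2\geq0,\qquad0\leq K\cdot s\leq K_{Y'/T}\cdot s=-s^2.
\end{equation}

The upper bound for $-s^2$ uses the surface swept out by the leaves of a foliation along a curve, as in \cite{BM}.

\begin{lemma}\label{lem:upper}
One has $-s^2\leq3\delta-4-\deg Z$.
\end{lemma}

\begin{proof}
Let $\mathcal T\subset T_{\PP^3}$ be the saturated kernel of $df$. It is a line bundle, and a subbundle along $T$. Under $\Omega^2_{\PP^3}\simeq T_{\PP^3}(-4)$, the saturation of the image of $f^*\Omega^2_{\PP^2}$ is $\mathcal T(-4)$. Thus $\deg\mathcal T|_T=4-3\delta+\deg Z$.

At a general point of $T$, both $\mathcal T$ and the normal bundle $N_s$ of $s$ are the tangent line to the fiber. This gives a rational isomorphism $\iota:\mathcal T|_T\dashrightarrow N_s$, and it suffices to show that $\iota$ has no poles.

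Fix $a\in T$ and a local generator $\xi$ of $\mathcal T$ near $a$. The flow of $\xi$ preserves $f$, hence also the map to $\oS$. So, for $y\in T$ near $a$ and small $z\in\CC$, the rule $(y,z)\mapsto(\exp(z\xi)(y),y)$ defines a holomorphic map from a bidisc to the component of $P\times_{\oS}T$ that dominates $T$. It induces a meromorphic map $\Psi$ to $Y'$ over $T$. For $y\neq a$ one has $\Psi(y,0)=s(y)$ and $\partial_z\Psi(y,0)=\iota(\xi)$.

If $a$ is simple, then $\Psi$ is holomorphic, so $\iota(\xi)$ has no pole. Otherwise $Y'=Y$ near the fiber over $a$. By relative semiampleness there is a holomorphic $l$-canonical form $\eta$ on a neighborhood of that whole fiber, for some $l\geq1$, which does not vanish at $s(a)$. The map $\Psi$ is holomorphic outside a discrete set, so $\Psi^*\eta$ is holomorphic on the bidisc. In local trivializations, its restriction to $z=0$ is a unit times $\iota(\xi)^l$. Again $\iota(\xi)$ has no pole.
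\end{proof}

The lower bound is a Hodge index argument of the kind introduced by Mumford \cite{Mum65}, with vertical correction terms as in \cite{Zha}. Condition (N) makes each simple point contribute an amount that does not depend on $g$.

\begin{lemma}\label{lem:lower}
One has $\sigma\leq12c\,(-s^2)$. If $\varphi$ is Galois, then $\sigma\leq340\,(-s^2)$.
\end{lemma}

\begin{proof}
Let $a$ be a simple point. Let $G$ be the simple divisor through it, and let $\Delta'$ be the component of $\pi^{-1}(\Delta)$ that $G$ dominates. By (N), the curve $\tD'=\Delta'\times_\Delta\tD$ is irreducible.

Suppose first that $g=1$. As $G$ has multiplicity one, its generic point maps into the smooth locus of $X\to\PP^2$, and so selects one line of the singular conic. Thus $G\to\Delta'$ factors rationally through $\tD'$, and its general fiber is reducible. If the fiber $Y_a$ is smooth, then the fibers of $\YY$ over general points of $\Delta'$ are irreducible. In that case $G$ is exceptional for $P\to\YY$, and $a$ contributes at least $1$ to $K_{Y'/Y}\cdot s$. If $Y_a$ is singular, it contributes at least $1/12$ to $K\cdot s$, by Theorem \ref{thm:arakelov}. Hence $-s^2=K\cdot s+K_{Y'/Y}\cdot s\geq\sigma/12$.

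Now let $g\geq2$. The fiber of $X\times_{\PP^2}T$ over $a$ consists of two $(-1)$-curves $C_1,C_2$ meeting once, and a section meets exactly one of them. Let $V_a$ be the pullback of $C_1-C_2$ to $Y'$. Then
\begin{equation}\label{eq:V}
V_a^2=-4c,\qquad V_a\cdot s=\pm1,\qquad V_a\cdot K=0.
\end{equation}
Only the last equality needs proof. Having shrunk $U$ beforehand, take an \'etale double cover of $U$ that induces $\tD'$ over $\Delta'$. Over this cover the two families of lines are distinct divisors of the conic bundle. Pull their difference back to the corresponding base change of $P$. The result is a divisor whose components are flat over an open subset of $\tD'$, and $V_a$ is one of its fibers. The degree of $K_\YY$ on these fibers is constant, because $\tD'$ is irreducible. It changes sign under the deck transformation. So it is zero.

Put $\zeta=K/(2g-2)-s$. The class $\zeta+\sum_a\frac{\zeta\cdot V_a}{4c}V_a$ has degree zero on the fibers, so its square is nonpositive. By \eqref{eq:V} that square is $\zeta^2+\sigma/(4c)$. Together with \eqref{eq:height}, this gives
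$$\frac\sigma{4c}\leq-\zeta^2\leq\frac{K\cdot s}{g-1}-s^2\leq2(-s^2).$$

If $\varphi$ is Galois, then $G_0$ acts on $Y'$ and fixes $K$ and the $V_a$. Replace $s$ in the definition of $\zeta$ by the average $\overline s$ of its $c$ translates. These are distinct sections, so $\overline s^2\geq s^2/c$, while the products with $K$ and $V_a$ are unchanged. The same computation and Hurwitz's bound $c\leq84(g-1)$ give
$$\frac\sigma4\leq\frac c{g-1}K\cdot s-s^2\leq85(-s^2).\qedhere$$
\end{proof}

\subsection{The degree bound}

\begin{proposition}\label{prop:bound}
In Setup \ref{setup:param}, if $L$ satisfies {\rm(N)}, then $d<36\deg\varphi$. If moreover $\varphi$ is Galois, then $d<1020$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:genuszero} one may assume that $g\geq1$. Let $\kappa=12c$, or $\kappa=340$ for the Galois assertion. By \eqref{eq:sigma} and Lemmas \ref{lem:upper} and \ref{lem:lower},
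$$d\delta\leq\kappa(3\delta-4-\deg Z)+2\deg Z<3\kappa\delta.\qedhere$$
\end{proof}

\begin{theorem}\label{thm:degree}
Let $X\to\PP^2$ be a standard conic bundle with smooth discriminant $\Delta$ of degree $d$, and assume that $(\Delta,\tD)$ is admissible. Then $\udeg(X)>(d/200)^{1/7}$. If $d\geq d_0$, then $X$ has no Galois parametrization.
\end{theorem}

\begin{proof}
Let $\varphi$ be a parametrization, and define $L$ as in Setup \ref{setup:param}. If $200(\deg\varphi)^7\leq d$, then $L$ satisfies (N) by Theorem \ref{thm:irreducible}. If $\varphi$ is Galois and $d\geq d_0$, then $L$ satisfies (N) by Corollary \ref{cor:galois}. Either case contradicts Proposition \ref{prop:bound}.
\end{proof}

\section{Specialization}\label{sec:specialization}

\subsection{The family}

\begin{setup}\label{setup:family}
Let $d\geq200$ be even, and let $q\in\CC[x_0,x_1,x_2]$ be a very general form of degree $d-4$. For $t\in\CC$ put $h_t=x_0^4+x_1^4+tx_2^4$. Consider the $\PP^2$-bundle over $\PP^2$ whose fiber coordinates $u,v,w$ have weights $d/2-2$, $d/2-4$, $0$ with respect to the $x_i$. In it define
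$$X_t:\qquad u^2=h_tv^2+2x_2^{d/2}vw+qw^2.$$
This is a conic bundle with discriminant $\Delta_t=\{x_2^d-h_tq=0\}$. Let $B\subset\mathbb A^1$ be the open set of those $t$ for which $\Delta_t$ is smooth.
\end{setup}

\begin{lemma}\label{lem:family}
In Setup \ref{setup:family}:
\begin{enumerate}
\item[\rm(i)] $0\in B$, and the $X_t$ form a smooth projective family of standard conic bundles over $B$;
\item[\rm(ii)] the pair $(\Delta_0,\tD_0)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Bertini's theorem, $\Delta_0$ is smooth away from the four points $x_2=h_0=0$. At these points the differential of its equation is $-q\,dh_0\neq0$. So $0\in B$.

For $t\in B$ the determinant of the quadratic form is a local coordinate $x$ along $\Delta_t$. Locally analytically the equation therefore becomes $u^2+v^2+xw^2=0$, and $X_t$ is smooth. Over $\Delta_t$, multiplying the equation of $X_t$ by $h_t$ gives $h_tu^2=(h_tv+x_2^{d/2}w)^2$. Hence the \'etale cover $\tD_t$ is obtained by adjoining a square root of $h_t/x_0^4$. The quadratic extension $k_t=k(\sqrt{h_t/x_0^4})$ has branch curve of degree $4$. By Lemma \ref{lem:components}(ii), $\tD_t$ is connected, so $X_t$ is standard.

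(ii) Take $\Lambda=\{h_0=0\}$. Proposition \ref{prop:tangency} gives (A1). The field $k_0$ contains the function field of the elliptic curve $y^2=1+x^4$, so it is not rational. Let $L$ be a rational quadratic extension with branch curve in $\Lambda$. Then $L\neq k_0$, and $Lk_0$ has degree $4$ over $k$ and branch curve $\Lambda$. By Lemma \ref{lem:components}(ii), the preimage of $\Delta_0$ for $Lk_0$ is irreducible. This preimage is birational to $\pi^{-1}(\Delta_0)\times_{\Delta_0}\tD_0$, which proves (A2).
\end{proof}

\subsection{The specialization theorem}

\begin{theorem}\label{thm:main}
For every integer $N\geq1$ there is a smooth projective family of complex threefolds $X_t$, over a Zariski open neighborhood $B$ of $0$ in $\mathbb A^1$, such that:
\begin{enumerate}
\item[\rm(i)] $\udeg(X_t)=2$ for every $t\in B\setminus\{0\}$;
\item[\rm(ii)] $\udeg(X_0)>N$;
\item[\rm(iii)] every $X_t$ with $t\neq0$ has a Galois parametrization, and $X_0$ has none.
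\end{enumerate}
One may take the family of Setup \ref{setup:family} with any even $d\geq\max\{200N^7,d_0\}$.
\end{theorem}

\begin{proof}
For $t\neq0$ the quartic $h_t=0$ is smooth. So $k_t$ is the function field of a del Pezzo surface of degree two, and is rational. Over $k_t$ the generic fiber of $X_t\to\PP^2$ has a point with $w=0$. Hence $\CC(X_t)\otimes_kk_t$ is purely transcendental over $\CC$, and it is quadratic over $\CC(X_t)$. This gives a parametrization of degree two, which is necessarily Galois. A parametrization of degree one would have $L=k$, which satisfies (N), and Proposition \ref{prop:bound} excludes it.

The assertions about $X_0$ follow from Lemma \ref{lem:family} and Theorem \ref{thm:degree}.
\end{proof}

\begin{remark}
Neither the value $2$ in (i) nor the dimension can be lowered, by \cite{KT} and the theorems of L\"uroth and Castelnuovo. The double covers in the proof do have a limit. It is the double cover of $X_0$ defined by $k_0$, which is birational to the product of $\PP^2$ with an elliptic curve.
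\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Very general conic bundles}

A \emph{rational multisection of degree $m$} of $X\to\PP^2$ is a rational surface in $X$ that maps onto $\PP^2$ with degree $m$. For degree two, part (i) below is the theorem of \cite{DJR}, proved there in the much better range $d\geq18$. For large $d$, part (ii) answers the question on parametrizations of degree two left open in that paper.

\begin{theorem}\label{thm:general}
Let $X\to\PP^2$ be a standard conic bundle whose discriminant is a very general curve of degree $d\geq200N^7$, where $N\geq1$. Then:
\begin{enumerate}
\item[\rm(i)] $X$ has no rational multisection of degree at most $N$;
\item[\rm(ii)] $X$ has no parametrization of degree at most $N$;
\item[\rm(iii)] if $d\geq d_0$, then $X$ is not birational to a quotient of a rational variety by a finite group.
\end{enumerate}
\end{theorem}

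\begin{proof}
Proposition \ref{prop:tangency} with $F_0=0$ and $h=1$ gives (A1) for $\Lambda=\emptyset$. Condition (A2) is then vacuous, as $\PP^2$ is simply connected. So $(\Delta,\tD)$ is admissible, and (ii) and (iii) follow from Theorem \ref{thm:degree}. If $L$ is the function field of a multisection as in (i), then $X_L(L)\neq\emptyset$. Thus $L$ fails (N), contradicting Theorem \ref{thm:irreducible}.
\end{proof}

\subsection{Linear systems over a ring of coefficients}

The degree comparisons in \cite[Section 5]{CS} assume that the specialized map is generically finite. The last result shows that this cannot always be arranged, even for a smooth family of images, by changing the base and choosing another linear system whose map has bounded degree.

Take the family of Theorem \ref{thm:main} with $N\geq2$, and embed it in $\PP^s_B$. Let $A$ be the local ring of a smooth curve dominating $B$, at a point over $0$. Let $\mathbb K$ be its field of fractions, and let $X_{\mathbb K}$ be the generic fiber of the family pulled back to $A$.

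\begin{corollary}
Let $g_0,\dots,g_s\in A[z_0,\dots,z_3]$ be forms of the same degree that define a dominant map $\PP^3_{\mathbb K}\dashrightarrow X_{\mathbb K}$ of degree at most $N$. Then their reductions $\overline g_0,\dots,\overline g_s\in\CC[z_0,\dots,z_3]$ do not define a generically finite map.
\end{corollary}

\begin{proof}
Otherwise the reductions define a parametrization of $X_0$. The valuation of $\mathbb K(\PP^3)$ given by the special fiber of $\PP^3_A$ then extends the valuation of $\mathbb K(X_{\mathbb K})$ given by $X_0$. The degree of the parametrization is the residue degree of this extension of valuations. It is therefore at most $[\mathbb K(\PP^3):\mathbb K(X_{\mathbb K})]\leq N$, contradicting Theorem \ref{thm:main}(ii).
\end{proof}

\end{document}
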